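\documentclass[letterpaper,DIV=15]{scrartcl}
\usepackage{amssymb,amsthm,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\sE}{\mathsf E}
\newcommand{\cS}{\mathcal S_2}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\aav}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The spectral gap of the quantum Sherrington-Kirkpatrick model\\ up to its critical point}
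\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Sherrington-Kirkpatrick Hamiltonian in a transverse field $b$ has a spectral gap which is bounded below, uniformly in the number of spins $N$, at every coupling $\lambda$ below the critical value $\lambda_c$ predicted by the theory of Bray, Moore, Miller and Huse. With high probability the bound holds simultaneously along the whole annealing path from $0$ to $\lambda$, so adiabatic evolution prepares the ground state in polynomial time. The threshold is sharp: asymptotically, the gap is at most $\sqrt{8b(\lambda_c-\lambda)}$. The proof determines the quenched free energy, including its term of order one, at temperatures of order $1/\ln N$, and deduces the gap from the vanishing of the total R\'enyi entropy. Competing phases are excluded by combining reflection positivity in imaginary time with the quantum Parisi formula.

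\medskip\noindent
{\small\textbf{Keywords:} Quantum spin glass, spectral gap, quantum phase transition, quantum annealing}
\end{abstract}

\tableofcontents

\section{Motivation}

In the Sherrington-Kirkpatrick (SK) model, $N$ Ising spins interact through the energy
\[
U(\sigma)=\frac1{\sqrt{2N}}\sum_{j,k=1}^Ng_{jk}\sigma_j\sigma_k ,
\]
where the $g_{jk}$ are independent standard normal variables. Its quantum version (QSK) is the operator
\begin{equation}
H_N(\lambda)=\lambda\,U(S^z_1,\dots,S^z_N)-b\sum_{j=1}^NS^x_j\qquad\text{on }(\mathbb C^2)^{\otimes N},
\end{equation}
built from the Pauli matrices. We fix $b>0$ and vary $\lambda\ge0$. Up to the unit of energy, raising $\lambda$ is the same as lowering the field. Let $E_0<E_1\le\dots$ be the eigenvalues of $H_N(\lambda)$. This paper is about the spectral gap
\[
\Delta_N(\lambda)=E_1(\lambda)-E_0(\lambda).
\]

The ground state is expected to change from a paramagnet to a glass at a critical coupling $\lambda_c$, and the gap is expected to stay open up to that point. Bray and Moore \cite{BM} described the paramagnetic phase of mean-field quantum glasses by one spin with a self-consistent retarded interaction, and located the transition by a condition on its susceptibility. Miller and Huse \cite{MH} carried this out for the QSK at zero temperature and predicted a gap which vanishes like $(\lambda_c-\lambda)^{1/2}$, up to a logarithm. Numerically, $b/\lambda_c\approx1.5$, and at this point $\Delta_N$ appears to be of order $N^{-1/3}$ \cite{BAGP}. The question also has an algorithmic side, since the minimum of $\Delta_N$ along a path of couplings controls the running time of quantum annealing.

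Rigorous work has concentrated on thermodynamics and overlaps. The limiting pressure exists \cite{Cr} and has a variational description \cite{AB,MW25}. It is annealed for $\beta\lambda<1$ \cite{LRRS}, while glass order persists at low temperature in a weak field \cite{LMRW}. Manai and Warzel found the exact phase boundary of a self-overlap-corrected variant of the model \cite{MW26a}. For the QSK itself, they proved the absence of replica order when $\lambda<b/4$ \cite{MW26b}.

We are not aware of an $N$-independent lower bound on $\Delta_N(\lambda)$ at any fixed $\lambda>0$. Stability theorems for gapped systems, such as \cite{BHM}, require the couplings of each spin to be summable, whereas here their absolute values add up to order $\sqrt N$. Gap estimates based on the Lee-Yang property \cite{RT,BGLW} do not cover frustrated signs. The limiting pressure does not detect individual eigenvalues. The classical counterpart of the problem is the gap of the Glauber dynamics. There, spectral criteria such as \cite{BB} also stop short of the critical point, and a proof for all $\beta<1$ has appeared only recently \cite{OAI}.

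\medskip
We work with the functional integral; see \cite{LRRS} for its derivation. Let $\TT=\RR/\beta\mathbb Z$, and let $|t|$ be the distance of $t\in\TT$ from $0$. The measure $\nu$ on paths $\xi:\TT\to\{-1,1\}$ gives the weight $b^n\,dt_1\cdots dt_n$ to each of the two paths which jump exactly at $t_1<\dots<t_n$, with $n$ even. Its mass is $2\cosh\beta b$, and
\[
Z_N(\beta,\lambda)\coloneqq\Tr e^{-\beta H_N(\lambda)}=\int e^{\lambda\cU}\,d\nu^{\otimes N},\qquad \cU\coloneqq-\int_\TT U(\xi_1(t),\dots,\xi_N(t))\,dt .
\]
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of both $L^2(\TT)$ and $L^2(\TT^2)$. The self-overlap and the replica overlap are the kernels
\[
Q_N=\frac1N\sum_{j=1}^N\xi_j\otimes\xi_j,\qquad R_N=\frac1N\sum_{j=1}^N\xi_j\otimes\xi_j' .
\]
Their norms are at most $\beta$, and the Gaussian process $\cU$ has covariance $\frac N2\|R_N\|^2$.

The space of real symmetric kernels in $L^2(\TT^2)$ is denoted by $\cS$. Products of kernels are operator products, and numbers are identified with constant kernels. The symbol $\le$ is the \emph{pointwise} order, and $\preceq$ is the operator order. A kernel is stationary if $x(t,s)=x(t-s)$. In that case we set
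\[
|x|_\kappa\coloneqq\int_\TT e^{\kappa|t|}|x(t)|\,dt,\qquad\kappa\ge0 .
\]
These norms are submultiplicative and dominate the operator norm.

Our main input from spin glass theory is the Parisi formula for the self-overlap-corrected pressure
\[
\cF_{N,u}(x)\coloneqq\frac1N\E\ln\int e^{\widehat\cU_u+\frac N2(x,Q_N)}d\nu^{\otimes N},\qquad\widehat\cU_u\coloneqq\sqrt u\,\cU-\frac{Nu}4\|Q_N\|^2,\qquad u\ge0 .
\]
By Jensen's inequality, $\cF_{N,u}$ is non-increasing in $u$. Let $\Pi$ be the set of $\preceq$-increasing step functions $\pi:[0,1]\to\cS$ with $\pi(0)=0$ and $|\pi(m)|\le1$ pointwise. Let $(\mathsf v_\alpha)$ be the Ruelle cascade associated with $\pi$, and let $(\mathsf w_\alpha)$ be centered Gaussian functions with covariance kernels $\pi_{\alpha\wedge\alpha'}$, where $\pi_{\alpha\wedge\alpha}=\pi(1)$. The Parisi functional is
\[
\cP_u(\pi,x)\coloneqq\E\ln\sum_\alpha\mathsf v_\alpha\int e^{\sqrt u(\mathsf w_\alpha,\xi)+\frac12(\xi,(x-u\pi(1))\xi)}\nu(d\xi)+\frac u4\int_0^1\|\pi(m)\|^2dm .
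\]
It is Lipschitz in $\pi$ with respect to $\int_0^1\|\pi(m)-\pi'(m)\|\,dm$ \cite[Prop.~1.5]{MW25}. For fixed $\beta$ and every $x\in\cS$, \cite[Thm.~2.3]{MW25} states, after a rescaling of time, that
\begin{equation}\label{eq:Parisi}
\cF_u(x)\coloneqq\lim_{N\to\infty}\cF_{N,u}(x)=\inf_{\pi\in\Pi}\cP_u(\pi,x).
\end{equation}

\section{The gapped phase of the quantum Sherrington-Kirkpatrick model}

\subsection{Self-consistent spin and critical coupling}

For $x\in\cS$ and $h\in L^2(\TT)$, let $\av{\cdot}_{x,h}$ be the one-spin probability measure proportional to $e^{\frac12(\xi,x\xi)+(h,\xi)}\nu(d\xi)$. We omit $h$ if it vanishes, and set
\[
T(x)\coloneqq\av{\xi\otimes\xi}_x=2\nabla\cF_0(x).
\]
For the free spin, $T(0)(t)=\cosh(b(\beta-2|t|))/\cosh\beta b\le2e^{-2b|t|}$. By Griffiths' inequality, the iterates $\varrho^{(0)}=0$, $\varrho^{(n+1)}=T(\lambda^2\varrho^{(n)})$ increase to a stationary kernel $\varrho=\varrho_{\beta,\lambda}$, which is increasing in $\lambda$. It is the smallest non-negative solution of the Bray-Moore equation
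\begin{equation}
\varrho=T(\lambda^2\varrho).
\end{equation}
The zero-temperature susceptibility and the critical coupling are
\begin{equation}
\chi(\lambda)\coloneqq\limsup_{\beta\to\infty}|\varrho_{\beta,\lambda}|_0,\qquad\lambda_c\coloneqq\sup\{\lambda\ge0:\lambda\chi(\lambda)<1\}.
\end{equation}
This is the criterion of \cite{BM,MH}.

\begin{prop}\label{prop:spin}
\begin{enumerate}
\item We have $b/2\le\lambda_c\le b$, and for $0\le\lambda<\lambda_c$,
\begin{equation}\label{eq:open}
\chi(\lambda)^{-1}+\lambda^2\chi(\lambda)\le2\lambda_c .
\end{equation}
\item For $0<\lambda_0<\lambda_c$ there are $\theta<1$, $\kappa>0$ and $\beta_0$ such that for all $\beta\ge\beta_0$ and $0\le\lambda\le\lambda_0$,
\begin{equation}\label{eq:decay}
\lambda_0|\varrho|_\kappa\le\theta,\qquad\varrho(t)\le4e^{-\kappa|t|}.
\end{equation}
\end{enumerate}
\end{prop}
We prove this in Subsection~\ref{s:spin}.

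\subsection{Spectral gap along the annealing path}

Our main result identifies $\lambda_c$ as the point at which the many-body gap first closes.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item For every $\lambda_1\in[0,\lambda_c)$ there is $\Delta>0$ such that for all large $N$,
\[
\PP\Big(\min_{0\le\lambda\le\lambda_1}\Delta_N(\lambda)\ge\Delta\Big)\ge1-N^{-1/11}.
\]
\item For every $\lambda\in[0,\lambda_c)$ and every $\Delta>\sqrt{8b(\lambda_c-\lambda)}$,
\[
\lim_{N\to\infty}\PP\big(\Delta_N(\lambda)\ge\Delta\big)=0 .
\]
In particular, $\min_{0\le\lambda\le\lambda_1}\Delta_N(\lambda)\to0$ in probability whenever $\lambda_1\ge\lambda_c$.
\end{enumerate}
\end{theorem}
The proof is completed in Section~\ref{s:main}. The upper bound has the exponent predicted in \cite{MH}. We do not determine the limit of $\Delta_N(\lambda)$, and we make no claim about the gap at an individual coupling $\lambda\ge\lambda_c$.

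\begin{cor}
Let $\lambda_1<\lambda_c$, and let $\varphi(t)$ solve $i\dot\varphi=H_N(\lambda_1t/t_f)\varphi$, starting from the product ground state of $H_N(0)$. With probability tending to one, $\varphi(t_f)$ is within distance $CN^2/t_f$ of a normalized ground state of $H_N(\lambda_1)$, where $C=C(b,\lambda_1)$.
\end{cor}
\begin{proof}
A union bound gives $\max_\sigma|U(\sigma)|\le2N$ outside an event of exponentially small probability. For a linear path with gap at least $\Delta$ and total change of norm $V$, the adiabatic theorem of \cite{JRS} bounds the error by $C(V\Delta^{-2}+V^2\Delta^{-3})/t_f$.
\end{proof}

\subsection{Free energy at logarithmically low temperature}

From now on we fix $\lambda_0\in(0,\lambda_c)$ and assume $0\le\lambda\le\lambda_0$ and $\beta\ge\beta_0$. The threshold $\beta_0$ will be increased finitely many times. Positive constants $c,C$ depend only on $b$ and $\lambda_0$, and $\Lambda$ stands for $(\ln N)^C$. Their values may change from line to line.

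Let $\nu_*$ be the one-spin measure $\av\cdot_{\lambda^2\varrho}$, and let $\cC$ be the covariance operator of $\xi\otimes\xi$ under $\nu_*$. It acts on $L^2(\TT^2)$. We set
\begin{equation}\label{eq:ppsi}
p(\beta,\lambda)\coloneqq\cF_0(\lambda^2\varrho)-\frac{\lambda^2}4\|\varrho\|^2,\qquad
\psi(\beta,\lambda)\coloneqq\sum_{n\ge1}\frac{\lambda^{2n}}{4n}\Big[2\Tr(\cC/2)^n-(\Tr\varrho^n)^2\Big].
\end{equation}

\begin{theorem}\label{thm:exp}
For all large $N$, uniformly in $\beta_0\le\beta\le(\ln N)^2$ and $0\le\lambda\le\lambda_0$,
\[
\big|\E\ln Z_N(\beta,\lambda)-Np(\beta,\lambda)-\psi(\beta,\lambda)\big|\le\Lambda/N .
\]
\end{theorem}

For $b=0$, the series $\psi$ reduces to the correction $\frac14\ln(1-\beta^2\lambda^2)$ of Aizenman, Lebowitz and Ruelle \cite{ALR}. Unlike in their setting, $p$ is not the annealed pressure, which grows like $\beta^2$.

The proof has three parts. Section~\ref{s:RP} shows that every self-overlap other than $\varrho$ has a free energy cost, with a lower bound which is polynomial in $1/\beta$. This includes self-overlaps which break the translation symmetry of imaginary time. Subsection~\ref{s:conc} deduces concentration of both overlaps by a conditional second moment argument, as in \cite{MW26a}. Subsection~\ref{s:cavity} computes their fluctuations with Talagrand's cavity method \cite{Tal}.

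The two coefficients in Theorem~\ref{thm:exp} are almost linear in $\beta$.

\begin{prop}\label{prop:linear}
There are numbers $e_0(\lambda),e_1(\lambda)$, bounded on $[0,\lambda_0]$, such that
\[
|p(\beta,\lambda)-\beta e_0(\lambda)|+|\psi(\beta,\lambda)-\beta e_1(\lambda)|\le e^{-c\beta}.
\]
The function $\lambda\mapsto e_0(|\lambda|)$ has a Lipschitz derivative on $[-\lambda_0,\lambda_0]$.
\end{prop}
This is shown in Subsection~\ref{s:linear}. The link to the gap is the R\'enyi entropy
\[
\mathfrak s_N(\lambda)\coloneqq2\ln Z_N(\beta,\lambda)-\ln Z_N(2\beta,\lambda).
\]
Since $Z_N(2\beta,\lambda)\le e^{-\beta E_0}Z_N(\beta,\lambda)$, it satisfies
\begin{equation}\label{eq:renyi}
\mathfrak s_N(\lambda)\ge\ln Z_N(\beta,\lambda)+\beta E_0(\lambda)\ge\tfrac12e^{-\beta\Delta_N(\lambda)} .
\end{equation}
Terms linear in $\beta$ cancel in $\mathfrak s_N$. Hence, if $\beta=K\ln N$ with a sufficiently large constant $K\ge1$, Theorem~\ref{thm:exp}, Proposition~\ref{prop:linear} and \eqref{eq:renyi} give
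\begin{equation}\label{eq:entropy}
\E\,\mathfrak s_N(\lambda)\le\Lambda/N,\qquad\big|\E E_0(\lambda)+Ne_0(\lambda)+e_1(\lambda)\big|\le\Lambda/N .
\end{equation}
Markov's inequality now yields a gap at each fixed $\lambda$.

\section{Analysis of the self-consistent spin}

\subsection{Correlation inequalities}

For $x\ge0$, the one-spin measure is a limit of Ising ferromagnets. The same holds for the measure $\av\cdot^I_x$ on an arc $I\subset\TT$ with free ends, in which any number of jumps is allowed. For a finite set $A$ of times, let $\xi_A=\prod_{t\in A}\xi(t)$.

\begin{lemma}\label{lem:corr}
Let $0\le x\le x'$ and $h\ge0$.
\begin{enumerate}
\item We have $0\le T(x)\le T(x')$. The covariance kernel $D$ of $\xi$ under $\av\cdot_{x',h}$ satisfies
\begin{equation}\label{eq:SL}
0\le D\le T(x)+T(x)(x'-x)D .
\end{equation}
\item The fourth cumulant $\Upsilon$ of $\xi$ under $\av\cdot_x$ satisfies
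\begin{equation}\label{eq:Ursell}
-2\,T(x)(t_1,t_2)\,T(x)(t_3,t_4)\le\Upsilon(t_1,t_2,t_3,t_4)\le0 .
\end{equation}
\item Let $0\le x_I\le x$ be supported in $I^2$, and let $A\subset I$ have even cardinality. Then
\begin{multline}\label{eq:cut}
0\le\av{\xi_A}_x-\av{\xi_A}^I_{x_I}\le\sum_{t\in A}\Big[\sum_{t'\in\partial I}T(x)(t,t')\\
+\int_I\int_\TT T(x)(t,t')\,(x-x_I)(t',s')\,\av{\xi(s')\xi_{A\setminus\{t\}}}_x\,ds'dt'\Big].
\end{multline}
If $|A|=2$, either term of the sum over $t\in A$ suffices.
\end{enumerate}
\end{lemma}
The proof, by random currents, is in Appendix~\ref{app}. We record three consequences.

First, take the norm $|\cdot|_\kappa$ in \eqref{eq:SL} with $h=0$. For stationary $0\le x\le x'$, this gives
\begin{equation}\label{eq:mono}
|T(x)|_\kappa^{-1}+|x|_\kappa\le|T(x')|_\kappa^{-1}+|x'|_\kappa .
\end{equation}
Second, \eqref{eq:SL} with $x'=x$ bounds the covariance in any non-negative field by $T(x)$. Since all moments of $\nu_*$ are non-negative,
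\begin{equation}\label{eq:subG}
\int e^{(f,\xi)}d\nu_*\le\int e^{(|f|,\xi)}d\nu_*\le e^{\frac12|\varrho|_0\|f\|^2},\qquad f\in L^2(\TT).
\end{equation}
Third, let $\Upsilon$ be the fourth cumulant of $\nu_*$, and define kernels on $\TT^2\times\TT^2$ by
\[
W_0(t,s;t',s')=\varrho(t-t')\varrho(s-s'),\qquad W=W_0+\tfrac12\Upsilon .
\]
Let $\mathsf S$ exchange the two variables of a function on $\TT^2$. It commutes with $W$. By \eqref{eq:Ursell} and the symmetry of $\Upsilon$,
\begin{equation}\label{eq:W}
\cC=W+W\mathsf S,\qquad0\le W\le W_0,\qquad|(W-W_0)(t,s;t',s')|\le\varrho(t-s).
\end{equation}
In particular, $\cC$ has norm at most $2|\varrho|_0^2$ on $L^2(\TT^2)$ and on bounded functions.

\subsection{Proof of Proposition~\ref{prop:spin}}\label{s:spin}

Both parts rest on an elementary observation about positive numbers $a_n$ and $\sigma>2$:
\begin{equation}\label{eq:trap}
a_{n_0}\le1\ \text{ and }\ a_{n+1}^{-1}+a_n\ge\sigma\ \text{ for all }n\ge n_0\quad\Longrightarrow\quad a_n\le\frac1{\sigma-1}<1\ \text{ for all }n>n_0 .
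\end{equation}

\noindent1. Suppose that $\lambda\chi<1$, where $\chi=\chi(\lambda)$, and pick $\lambda<\lambda'<\frac12(\chi^{-1}+\lambda^2\chi)\le\chi^{-1}$. There is $\sigma>2$ such that, for large $\beta$,
\[
\lambda'|\varrho|_0\le1,\qquad|\varrho|_0^{-1}+\lambda^2|\varrho|_0\ge\sigma\lambda' .
\]
The kernels $r_0=\varrho$, $r_{n+1}=T(\lambda'^2r_n)$ increase and dominate the iterates which define $\varrho_{\beta,\lambda'}$. By \eqref{eq:mono} with $x=\lambda^2\varrho$ and $x'=\lambda'^2r_n$, the numbers $a_n=\lambda'|r_n|_0$ satisfy the hypothesis of \eqref{eq:trap}. Thus $\lambda'\chi(\lambda')<1$, which proves \eqref{eq:open}. Since $\chi(0)=1/b$, the case $\lambda=0$ gives $\lambda_c\ge b/2$. The bound $\chi(\lambda)\ge1/b$ gives $\lambda_c\le b$.

\medskip\noindent2. By monotonicity we may take $\lambda=\lambda_0$. Put $a_n(\kappa)=\lambda_0|\varrho^{(n)}|_\kappa$. There is $\theta_0<1$ with $a_n(0)\le\theta_0$ for all $n$ and all large $\beta$. By \eqref{eq:mono}, $\sigma_n(\kappa)\coloneqq a_{n+1}(\kappa)^{-1}+a_n(\kappa)$ is non-decreasing in $n$.

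We claim that for each $n$, $a_n(\kappa)\to a_n(0)$ as $\kappa\downarrow0$, uniformly in large $\beta$. This is explicit for $n=1$. Assume it for $n$. The inequality $\sigma_n\ge\sigma_0$ reads $a_{n+1}^{-1}\ge a_1^{-1}-a_n$, and at $\kappa=0$ the right side is at least $\theta_0^{-1}-\theta_0>0$. So $a_{n+1}(\kappa)$ is bounded uniformly in $\beta$ for some $\kappa>0$. The claim for $n+1$ follows by convexity in $\kappa$.

At $\kappa=0$, \eqref{eq:SL} gives $a_{n+1}-a_n\le\theta_0^2(a_n-a_{n-1})$. Therefore $\sigma_n(0)\ge\theta_0+\theta_0^{-1}-\theta_0^{2n}$, which exceeds $2$ for some $n=n_0$. By the claim, \eqref{eq:trap} applies to $a_n(\kappa)$ for some $\kappa\in(0,2b]$ and $\sigma>2$ which do not depend on $\beta$. This proves the first bound in \eqref{eq:decay}. The second follows from $\varrho\le T(0)+\lambda^2T(0)\varrho\varrho$, which is \eqref{eq:SL} with $x=0$. \qed

\subsection{Proof of Proposition~\ref{prop:linear}}\label{s:linear}

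We first show that local correlations hardly depend on the length of the circle.

\begin{lemma}\label{lem:local}
Let $\beta'\ge\beta$. At times in $[-\beta/8,\beta/8]$, the two-point and four-point functions of $\nu_*$ on the circles of lengths $\beta$ and $\beta'$ differ by at most $C\beta e^{-\kappa\beta/8}$.
\end{lemma}
\begin{proof}
Let $I=[-\beta/4,\beta/4]$, and let $\varrho_I$ be the limit of the Bray-Moore iteration on $I$ with free ends. It suffices to compare each circle with $I$. By induction along the iteration, $E\coloneqq\varrho-\varrho_I\ge0$ on $I^2$. Write $d(t)=\dist(t,\partial I)$. We apply \eqref{eq:cut} with $x=\lambda^2\varrho$ and $x_I=\lambda^2\varrho_I$, and bound the boundary terms and the part $s'\notin I$ by \eqref{eq:decay}:
\[
E(t,s)\le\lambda^2\int_{I^2}\varrho(t-t')E(t',s')\varrho(s'-s)\,ds'dt'+Ce^{-\kappa d(t)} .
\]
Since $d(t)\le|t-t'|+d(t')$, it follows that $\sup_{t,s}e^{\kappa d(t)}E(t,s)\le C/(1-\theta^2)$. Consequently $\int(x-x_I)(t',s')\,ds'\le C\beta e^{-\kappa d(t')}$. Inserting this in \eqref{eq:cut} with $|A|=4$ completes the proof.
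\end{proof}

By this lemma and \eqref{eq:decay}, $\varrho_{\beta,\lambda}$ converges as $\beta\to\infty$ to a function $\varrho_{\infty,\lambda}$ on $\RR$ whose integral is $\chi(\lambda)$.

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
By \eqref{eq:SL} and \eqref{eq:decay}, the solutions $\varrho,\varrho'$ at couplings $\lambda<\lambda'\le\lambda_0$ satisfy
\[
\|\varrho'-\varrho\|_\infty\le\theta^2\|\varrho'-\varrho\|_\infty+C(\lambda'^2-\lambda^2).
\]
So $\varrho$ is Lipschitz in $\lambda^2$, uniformly in $\beta$. The chain rule and the Bray-Moore equation give $\partial p/\partial(\lambda^2)=\frac14\|\varrho\|^2$, that is,
\[
p(\beta,\lambda)=\ln(2\cosh\beta b)+\frac\beta4\int_0^{\lambda^2}\!\!\int_\TT\varrho_{\beta,\sqrt v}(t)^2\,dt\,dv .
\]
The assertions on $p$ follow, with $e_0(\lambda)=b+\frac14\int_0^{\lambda^2}\!\int_\RR\varrho_{\infty,\sqrt v}(t)^2\,dt\,dv$.

For $\psi$ it suffices to show that $|\psi(\beta',\lambda)/\beta'-\psi(\beta,\lambda)/\beta|\le e^{-c\beta}$ for $\beta\le\beta'\le2\beta$. By \eqref{eq:W}, the $n$th bracket in \eqref{eq:ppsi} equals
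\[
\Tr(W^n-W_0^n)+\Tr(W^n\mathsf S),
\]
where the traces are integrals over times $t_1,s_1,\dots,t_n,s_n$. Both integrands are bounded by a product of $2n$ factors $\varrho$. These are arranged along two loops in the first term and along a single loop in the second. Let $\ell$ be the total length of the $2n$ steps. On either circle we split the integrals into three parts.

By \eqref{eq:decay}, the region $\ell>\beta/32$ contributes at most $C\beta^2e^{-\kappa\beta/32}(\theta/\lambda_0)^{2n}$.

The region where $\ell\le\beta/32$ and $|t_1-s_1|>\beta/16$ occurs only in the first term. There $|t_i-s_i|>\beta/32$ for all $i$. We telescope $W^n-W_0^n$ and use the last bound in \eqref{eq:W} on the factor $W-W_0$. This yields the same estimate with an extra factor $n$.

In the remaining region we rotate $t_1$ to $0$, which produces the length of the circle as a factor. All times then lie in $[-\beta/8,\beta/8]$, and the domain is the same for both circles. By telescoping and Lemma~\ref{lem:local}, the two integrals differ by at most $Cn\beta^2e^{-\kappa\beta/8}(\theta/\lambda_0)^{2n}$.

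Multiplying these bounds by $\lambda^{2n}/4n$ and summing over $n$ finishes the proof.
\end{proof}

\section{Reflection positivity and the exclusion of competing phases}\label{s:RP}

In this section $\beta$ is fixed while $N\to\infty$. Let $0\le v\le\lambda^2$, and set
\[
\eps\coloneqq\beta^{-2},\qquad w\coloneqq\max\{v,\eps\},\qquad u\coloneqq w-\eps,\qquad p_w\coloneqq p(\beta,\lambda)+\frac{\lambda^2-w}4\|\varrho\|^2 .
\]
The functional
\begin{equation}
A(x)\coloneqq\cF_u\big((\lambda^2-w)\varrho+wx\big)-\frac w4\|x\|^2-p_w,\qquad x\in\cS,
\end{equation}
will bound the contribution of self-overlaps near $x$ to the pressure. The QSK corresponds to $v=\lambda^2$, and smaller $v$ occur in an interpolation.

\begin{prop}\label{prop:cost}
For all $x\in\cS$, we have $A(x)\le-\beta^{-23}\min\{\|x-\varrho\|^2,1\}$.
\end{prop}

\subsection{Strategy and preparations}

The annealed bound $\cF_u\le\cF_0$ reads
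\begin{equation}\label{eq:ann}
A(\varrho+d)\le\ln\int e^{\frac w2(d,\,\xi\otimes\xi-\varrho)}d\nu_*-\frac w4\|d\|^2 .
\end{equation}
If $u=0$, Hoeffding's lemma bounds the logarithm by $\frac18\eps^2\beta^2\|d\|^2=\frac\eps8\|d\|^2$, and the proposition follows. We therefore assume $u>0$, so that $w=v\le\lambda^2$. By Taylor's theorem and \eqref{eq:W}, the logarithm is at most $\frac w4\theta^2\|d\|^2+Cw\beta^3\|d\|^3$. Hence
\begin{equation}\label{eq:loc}
A(\varrho+d)\le-c\,\eps\|d\|^2\qquad\text{for }\|d\|\le2\beta^{-4}.
\end{equation}

The difficulty lies far from $\varrho$, where the annealed bound is useless. We will use reflection positivity. The correction $-\frac{Nu}4\|Q_N\|^2$ in $\cF_u$ has the wrong sign for this, so we pass to the uncorrected pressure and define
\begin{align}
\cG(x)&\coloneqq\lim_{N\to\infty}\frac1N\E\ln\int\exp\Big(\sqrt u\,\cU+\frac N2\big((\lambda^2-w)\varrho+\eps x,Q_N\big)\Big)d\nu^{\otimes N},\label{eq:G}\\
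\Psi(x)&\coloneqq\cG(x)-\frac\eps4\|x\|^2-p_w .
\end{align}

Two standard facts will be used repeatedly. The first is Gaussian concentration. If $Z$ is a partition function, possibly restricted to a non-random set, whose Gaussian exponent has variance at most $V$, then
\begin{equation}\label{eq:Gconc}
\PP(|\ln Z-\E\ln Z|>t)\le2e^{-t^2/2V}.
\end{equation}
The second is compactness. Let $\cJ_L$ be the event that the $N$ paths have at most $LN$ jumps in total, and let $P_M$ average functions over $M$ equal cells of $\TT$. A path with $n$ jumps has $\|\xi-P_M\xi\|^2\le n\beta/M$, and $\int e^nd\nu\le2e^{e\beta b}$. Thus
\begin{equation}\label{eq:compact}
\nu^{\otimes N}(\cJ_L^c)\le\big(2e^{e\beta b-L}\big)^N,\qquad\|R_N-P_MR_NP_M\|\le2\beta\sqrt{L/M}\quad\text{on }\cJ_L\times\cJ_L .
\end{equation}
On these events, $Q_N$ and $R_N$ therefore lie in a compact set $\cK_L\subset L^2(\TT^2)$ which does not depend on $N$.

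For $x$ in a bounded set and $L$ large, restricting \eqref{eq:G} to $\cJ_L$ does not affect the limit. Now use $\|Q_N\|^2=2(y,Q_N)-\|y\|^2+\|Q_N-y\|^2$. For a lower bound we drop the last term, and for an upper bound we cover $\cK_L$ by finitely many small balls. By \eqref{eq:Gconc}, the limit \eqref{eq:G} exists and equals
\[
\sup_{y\in\cS}\Big[\cF_u\big((\lambda^2-w)\varrho+\eps x+uy\big)-\frac u4\|y\|^2\Big].
\]
The substitution $wx'=\eps x+uy$ turns this into
\begin{equation}\label{eq:supconv}
\Psi(x)=\sup_{x'\in\cS}\Big[A(x')-\frac{w\eps}{4u}\|x-x'\|^2\Big].
\end{equation}
In particular, $A\le\Psi$. The functional $\cG$ is Lipschitz. It is also weakly sequentially continuous, because weak convergence is uniform on the compact set $\cK_L$.

Finally, we recall Guerra's interpolation \cite{Gue}. For $s\in[0,1]$, let $\aav\cdot_s$ be the duplicated Gibbs measure on paths and cascade labels with weights $\mathsf v_\alpha$ and exponent
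\[
\widehat\cU_{su}+\sqrt{(1-s)u}\sum_j(\mathsf w_{j,\alpha},\xi_j)+\frac N2\big(x-(1-s)u\pi(1),Q_N\big).
\]
Here the $\mathsf w_j$ are independent copies of $\mathsf w$. Under $\E\aav\cdot_s$, the kernel $\pi_{\alpha\wedge\alpha'}$ has the law of $\pi(m)$ with $m$ uniform on $[0,1]$ \cite{Pan,Tal}. Gaussian integration by parts gives
\begin{equation}\label{eq:sumrule}
\cP_u(\pi,x)-\cF_{N,u}(x)=\frac u4\int_0^1\E\aav{\|R_N-\pi_{\alpha\wedge\alpha'}\|^2}_s\,ds .
\end{equation}
This holds for bounded $\pi$, whether or not $|\pi|\le1$. Together with \eqref{eq:Parisi}, it shows that $\cF_{N,u}\le\cF_u$ for every $N$.

\subsection{Reflections of kernels}

Let $I$ be a half circle, $I'$ the opposite one, and $\mathsf r$ the reflection which exchanges them. We identify $L^2(I')$ with $L^2(I)$ through $\mathsf r$. For $x\in\cS$ we write, in block form,
\[
x=\begin{pmatrix}x_1&k\\k^*&x_2\end{pmatrix},\qquad x^I\coloneqq\begin{pmatrix}x_1&|k^*|\\|k^*|&x_1\end{pmatrix},\qquad x^{I'}=\begin{pmatrix}x_2&|k|\\|k|&x_2\end{pmatrix},
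\]
where $|k|=(k^*k)^{1/2}$ is the operator modulus. Then
\begin{equation}\label{eq:norms}
\|x^I\|^2+\|x^{I'}\|^2=2\|x\|^2 .
\end{equation}
The map $k\mapsto|k|$ is continuous in the Hilbert-Schmidt norm \cite{AY}. Hence $x^I$ varies continuously as $I$ slides around $\TT$.

We call a kernel \emph{reflection positive} if it is stationary and $k\succeq0$. A path measure is reflection positive if, for every $I$, it is invariant under $\mathsf r$ and gives a non-negative integral to $F\cdot(F\circ\mathsf r)$ for all bounded real $F$ which depend only on the times in $I$.

The measures $\nu$ and $e^{\sqrt u\,\cU}\nu^{\otimes N}$ have this property: given the spins at the two ends of $I$, the two halves are independent and identically distributed. Multiplication by $e^{\frac N2(x,Q_N)}$ with a reflection positive $x$ preserves the property, as one sees by expanding the cross term \cite{FILS}. So $T$ maps reflection positive kernels to reflection positive kernels, and $\varrho$ is reflection positive.

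The next lemma adapts to kernels the idea of proving symmetry of optimizers by reflecting them \cite{FILS,Lop}.

\begin{lemma}\label{lem:reflect}
\begin{enumerate}
\item For every $x\in\cS$ and every $I$, we have $2\Psi(x)\le\Psi(x^I)+\Psi(x^{I'})$.
\item A non-empty compact subset of $\cS$ which is closed under all maps $x\mapsto x^I$ contains a reflection positive kernel.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k=\sum_ls_l\,f_l\otimes g_l$ be the singular value decomposition.

1. The part of $\frac{N\eps}2(x,Q_N)$ which couples the two halves is $\eps\sum_{j,l}s_l(f_l,\xi_j)(g_l,\xi_j\circ\mathsf r)$. Expanding its exponential writes the partition function $Z(x)$ in \eqref{eq:G} as $\sum_nB(F_n,G_n)$. Here $B(F,G)$ is the integral of $F\cdot(G\circ\mathsf r)$ with respect to the measure in \eqref{eq:G} at $x=0$, so $B$ is a non-negative form. The functions $F_n$ are built from $x_1$ and the $\sqrt{s_l}f_l$, and the $G_n$ are built in the same way from $x_2$ and the $\sqrt{s_l}g_l$. Thus $\sum_nB(F_n,F_n)=Z(x^I)$ and $\sum_nB(G_n,G_n)=Z(x^{I'})$. The Cauchy-Schwarz inequality gives $Z(x)^2\le Z(x^I)Z(x^{I'})$, and we conclude with \eqref{eq:norms}.

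2. Let $x_0$ be the stationary kernel $x_0(t)=\int_0^1(e^{-Et}+e^{-E(\beta-t)})\,dE$, $0\le t\le\beta$. Its off-diagonal block $k_0$ is positive and injective, by uniqueness of Laplace transforms. Choose $x$ in the given set which maximizes $(x_0,x)$. Then for every $I$,
\[
0\ge(x_0,x^I+x^{I'}-2x)=2\sum_ls_l\,\big(f_l-g_l,\,k_0(f_l-g_l)\big).
\]
Hence $f_l=g_l$ whenever $s_l>0$, so $k=k^*\succeq0$. The symmetry of $k$ for all $I$ means that
\[
x(\tau+t,\tau-s)=x(\tau+s,\tau-t)
\]
for every $\tau$ and almost all $t,s\in(0,\beta/2)$. For almost every $\ell=t+s$, the function $\tau\mapsto x(\tau+\ell,\tau)$ is therefore invariant under almost all small shifts. So it is constant, and $x$ is stationary.
\end{proof}

\subsection{Reflection positive phases are paramagnetic}

\begin{lemma}\label{lem:rigid}
If $Q$ is a reflection positive local maximizer of $\Psi$, then $Q=\varrho$ and $\Psi(Q)\le0$.
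\end{lemma}
\begin{proof}
Let $\av\cdot$ be the Gibbs measure of \eqref{eq:G} at $x=Q$. It is reflection positive. We call a sequence of non-random events $B$, for one or two replicas, \emph{negligible} if $\limsup_NN^{-1}\E\ln\aav{1_B}<0$. By \eqref{eq:Gconc}, this is equivalent to exponential decay of $\E\aav{1_B}$.

\medskip\noindent\emph{Step 1: confinement of the overlaps.}
Local maximality gives $\cG(Q+h)\le\cG(Q)+\frac\eps2(h,Q)+\frac\eps4\|h\|^2$ for small $h$. By Markov's inequality, $\{(h,Q_N-Q)>\delta\}$ is negligible for every $h$ and every $\delta>0$. So is $\cJ_L^c$ for large $L$. By compactness of $\cK_L$, the event $\{\|Q_N-Q\|>\delta\}$ is negligible. As a limit of self-overlaps, $Q$ satisfies $Q\succeq0$ and $\Tr Q\le\beta$. Being stationary, it is continuous, with $|Q|\le1$.

Let $f$ be supported in a half circle $I$. Reflection positivity gives $\av F^2\le\av{F\cdot(F\circ\mathsf r)}$ for every monomial $F$ in the variables $(f,\xi_j)$. Summing the exponential series, we find
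\[
\aav{e^{sN(f,R_Nf)}}\le\av{e^{sN(f\circ\mathsf r,\,Q_Nf)}},\qquad s>0 .
\]
On the right side, $N^{-1}\E\ln$ tends to $s(f\circ\mathsf r,Qf)+O(s^2)$. Hence the events
\begin{equation}\label{eq:negl}
\{(f,R_Nf)>(f\circ\mathsf r,Qf)+\delta\}\qquad\text{and}\qquad\{R_N\notin\cK_L\}
\end{equation}
are negligible.

Put $x=(\lambda^2-w)\varrho+wQ$. The integrand of $\cF_{N,u}(x)$ equals that of $\cG(Q)$ times
\[
\exp\Big(\frac{Nu}4\big(\|Q\|^2-\|Q_N-Q\|^2\big)\Big).
\]
Since $Q_N$ concentrates at $Q$, it follows that $\Psi(Q)=A(Q)$, and that negligible events are also negligible for the Gibbs measure of $\cF_{N,u}(x)$. Jensen's inequality then gives
\begin{equation}\label{eq:subgrad}
\cF_u(x+h)\ge\cF_u(x)+\tfrac12(h,Q),\qquad h\in\cS .
\end{equation}

\noindent\emph{Step 2: reduction to a scalar order parameter.}
Let $\pi_n\in\Pi$ be a minimizing sequence for $\cP_u(\cdot,x)$, and let $B=\{R_N\notin\mathcal B\}$ be one of the events \eqref{eq:negl}. Condition on the cascade weights. Gaussian integration by parts shows that $N^{-1}\E\ln\aav{1_B}_s$ is Lipschitz in $s$, uniformly in $N$, $n$ and the weights. At $s=1$ it does not depend on the cascade and is asymptotically negative. By \eqref{eq:Gconc}, there is $s_B<1$, independent of $n$, such that $\E\aav{1_B}_s\to0$ for $s\in[s_B,1]$. Letting $N\to\infty$ in \eqref{eq:sumrule}, we obtain
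\[
\frac u4(1-s_B)\int_0^1\dist(\pi_n(m),\mathcal B)^2\,dm\le\cP_u(\pi_n,x)-\cF_u(x)\longrightarrow0 .
\]
Thus the laws of $\pi_n(m)$ are relatively compact. Every limit law is supported on kernels $k\succeq0$ with
\begin{equation}\label{eq:dom}
(f,kf)\le(f\circ\mathsf r,Qf)\qquad\text{for all half circles $I$ and all }f\in L^2(I).
\end{equation}

We claim that such a kernel is a constant in $[0,\min Q]$. By Widder's theorem \cite{Wid}, a continuous function for which $Q(t+s)$ is a positive semidefinite kernel on $(0,\beta/2)$ has the form $Q(t)=\int_\RR e^{-Et}\varsigma(dE)$ on $(0,\beta)$, with a positive measure $\varsigma$. Write $k=\sum_lh_l\otimes h_l$. For $I=(0,\beta/2)$, \eqref{eq:dom} gives
\[
(f,h_l)^2\le\int\Big(\int_If(t)e^{-Et}dt\Big)^2\varsigma(dE).
\]
By the Riesz representation theorem, $h_l(t)=\int g(E)e^{-Et}\varsigma(dE)$ on $I$, with $\int g^2d\varsigma\le1$. So $h_l$ extends analytically to the vertical strip over $I$, where $|h_l(t)|^2\le Q(2\operatorname{Re}t)\le1$. The same holds for every half circle. These extensions fit together to a bounded entire function, so $h_l$ is constant. Letting $f$ approach a point mass in \eqref{eq:dom} proves the claim.

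By the Lipschitz continuity of $\cP_u$, we may now replace $\pi_n(m)$ by its projection onto these constants, which is $\min\{\beta^{-2}(1,\pi_n(m)1),\min Q\}$. This is increasing in $m$. Helly's theorem yields a minimizer with constant kernels. We identify it with its distribution $\mu$, which satisfies
\begin{equation}\label{eq:qstar}
q_*\coloneqq\max\supp\mu\le\min Q .
\end{equation}
By \eqref{eq:sumrule}, $\mu$ minimizes $\cP_u(\cdot,x)$ among all probability measures on $[0,2]$.

\medskip\noindent\emph{Step 3: optimality conditions.}
For constant kernels the functional has its classical form,
\[
\cP_u(\mu,x)=\Phi(0,0)+\frac{u\beta^2}4\int q^2\mu(dq),\qquad\partial_q\Phi+\frac u2\big(\partial_y^2\Phi+\mu[0,q]\,(\partial_y\Phi)^2\big)=0,
\]
where $\Phi(q,y)=\ln\int e^{\frac12(\xi,(x-uq)\xi)+y(1,\xi)}\nu(d\xi)$ for $q\ge q_*$. This terminal function is even and convex, and its derivatives are bounded. The usual calculation \cite{AC,JT} therefore applies; we recall it. Set $m_q=\beta^{-1}\partial_y\Phi(q,\cdot)$ and $c_q=m_q'$, and let
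\[
dY_q=u\,\mu[0,q]\,\partial_y\Phi(q,Y_q)\,dq+\sqrt u\,d\mathsf B_q,\qquad Y_0=0,
\]
with a Brownian motion $\mathsf B$. By It\^o's formula, $m_q(Y_q)$ is a martingale, and $\Gamma(q)\coloneqq\E\,m_q(Y_q)^2$ satisfies $\Gamma(0)=0$ and $\Gamma'(q)=u\,\E\,c_q(Y_q)^2$. The Feynman-Kac formula for the linearized equation shows that the derivative of $\cP_u$ in the direction $\tilde\mu-\mu$ is
\[
\frac{u\beta^2}2\int\Big(\int_q^2(\Gamma(r)-r)\,dr\Big)(\tilde\mu-\mu)(dq).
\]
So $\mu$ is supported on the minimizers of the inner integral, whence
\begin{equation}\label{eq:opt}
\Gamma(q)=q\quad\text{and}\quad u\,\E\,c_q(Y_q)^2\le1\qquad\text{for }q\in\supp\mu .
\end{equation}

Let $G=x-uq_*$. The same Feynman-Kac formula gives $\nabla_x\cP_u(\mu,x)=\frac12\E\av{\xi\otimes\xi}_{G,Y_{q_*}}$. Since $\cP_u(\mu,\cdot)\ge\cF_u$, with equality at $x$, \eqref{eq:subgrad} identifies this gradient as $\frac12Q$. Let $D_y$ be the covariance kernel of $\xi$ under $\av\cdot_{G,y}$. The mean of $\xi(t)$ under this measure is $m_{q_*}(y)$, and $\Gamma(q_*)=q_*$. Using \eqref{eq:qstar}, we arrive at
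\[
D\coloneqq Q-q_*=\E\,D_{Y_{q_*}},\qquad G=(\lambda^2-w)\varrho+wD+\eps q_*\ge0 .
\]
By Lemma~\ref{lem:corr}, $D_y=D_{-y}\ge0$. So $|D_y|_0=c_{q_*}(y)$, and \eqref{eq:opt} implies $|D|_0\le u^{-1/2}$.

\medskip\noindent\emph{Step 4: comparison with $\varrho$.}
Let $\delta=(G-\lambda^2\varrho)_+$, the pointwise positive part. Then $\delta\le w(D-\varrho)_++\eps q_*$. We apply \eqref{eq:SL} to the pair $G-\delta\le G$, and use $T(G-\delta)\le\varrho$:
\begin{equation}\label{eq:Dy}
D_y\le\varrho+\varrho\,\delta\,D_y .
\end{equation}
Averaging over $y$ and integrating over time gives $|\delta|_0\le w|\varrho|_0|D|_0|\delta|_0+q_*/\beta$. Moreover,
\[
w|D|_0|\varrho|_0\le(\sqrt u+\eps\beta)|\varrho|_0\le\theta+C/\beta .
\]
For large $\beta_0$ we thus have $|\delta|_0\le Cq_*/\beta$, and \eqref{eq:Dy} yields
\begin{equation}\label{eq:cbar}
\bar c\coloneqq\sup_yc_{q_*}(y)\le\frac{|\varrho|_0}{1-|\varrho|_0|\delta|_0}<u^{-1/2}.
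\end{equation}

\noindent\emph{Step 5: $q_*=0$.}
Suppose that $q_*>0$. By \eqref{eq:cbar}, $\Gamma'(q_*)<1$. Since $\Gamma(q)=q$ on $\supp\mu$, the point $q_*$ is isolated in the support. Let $q_0$ be the preceding point of the support, or $0$ if there is none, and put $\ell=q_*-q_0$. Given $Y_{q_0}=y_0$, the variable $Y=Y_{q_*}$ has a density proportional to
\[
\exp\Big(\mu[0,q_0]\,\Phi(q_*,y)-\frac{(y-y_0)^2}{2u\ell}\Big),
\]
and the conditional mean of $m_{q_*}(Y)$ is $m_{q_0}(y_0)$. Differentiation in $y_0$ gives $u\ell\,c_{q_0}(y_0)=\operatorname{Cov}(m_{q_*}(Y),Y\,|\,y_0)$. As $m_{q_*}$ is increasing and $\bar c$-Lipschitz,
\[
\ell=\Gamma(q_*)-\Gamma(q_0)=\E\operatorname{Var}(m_{q_*}(Y)\,|\,Y_{q_0})\le\bar c\,u\ell\;\E\,c_{q_0}(Y_{q_0}).
\]
The last expectation is at most $u^{-1/2}$. If $q_0\in\supp\mu$, this follows from \eqref{eq:opt}. Otherwise $\mu[0,q_0]=0$, and $c_{q_0}$ is a Gaussian average of $c_{q_*}$. In both cases \eqref{eq:cbar} gives the contradiction $\ell<\ell$.

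Hence $q_*=0$ and $\delta=0$. By \eqref{eq:Dy}, $Q=T(G)\le\varrho$. Finally, \eqref{eq:SL} for the pair $G\le\lambda^2\varrho$ gives $|\varrho-Q|_0\le\theta^2|\varrho-Q|_0$. So $Q=\varrho$, and $\Psi(Q)=A(\varrho)\le0$ by \eqref{eq:ann}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cost}}

Since $\cG$ is Lipschitz and weakly sequentially continuous, every maximizing sequence for $\Psi$ has a norm-convergent subsequence. The maximizers thus form a non-empty compact set. By Lemma~\ref{lem:reflect}, this set is closed under reflections and contains a reflection positive kernel. Lemma~\ref{lem:rigid} gives
\begin{equation}\label{eq:global}
A\le\Psi\le0 .
\end{equation}

It remains to exclude near-maximizers far from $\varrho$. Set $r_1=\beta^{-10}$ and $r_2=\beta^{-4}$. In \eqref{eq:supconv}, we use \eqref{eq:loc} if $\|x'-\varrho\|\le2r_2$, and \eqref{eq:global} otherwise. Since $w\ge u$, there is a constant $c_1\in(0,\frac12]$ such that
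\begin{equation}\label{eq:shell}
\Psi(x)\le-c_1\eps\|x-\varrho\|^2\qquad\text{for }\|x-\varrho\|\le r_2 .
\end{equation}
In particular, $\Psi\le-\eta$ on the shell $r_1\le\|x-\varrho\|\le r_2$, where $\eta\coloneqq c_1\beta^{-22}$. It suffices to show that
\[
\Psi_*\coloneqq\sup\{\Psi(x):\|x-\varrho\|\ge r_1\}\le-\eta/2 .
\]
Assume the contrary.

We first check that the supremum is attained. A maximizing sequence $x_n$ eventually lies beyond the shell. Along a subsequence, $x_n\to x$ weakly and $\|x_n-x\|^2\to\gamma$. Then $\Psi_*=\Psi(x)-\eps\gamma/4$, so $\gamma\le r_1^2$ by \eqref{eq:global}. Hence $\|x-\varrho\|^2\ge r_2^2-r_1^2\ge r_1^2$. So $x$ is admissible, which forces $\gamma=0$. The set $\mathcal M$ of admissible maximizers is therefore non-empty and compact. It lies beyond the shell, so it consists of local maximizers of $\Psi$.

Let $x\in\mathcal M$. By Lemma~\ref{lem:reflect} and \eqref{eq:global}, $\Psi(x^I)\ge2\Psi_*>-\eta$ for every $I$. So no $x^I$ lies in the shell. As $I$ slides around the circle, $x^I$ moves continuously. Hence either all $x^I$ lie beyond the shell, or $\|x^I-\varrho\|<r_1$ for all $I$.

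The second alternative is impossible. Indeed, $x=x^I$ on $I^2$, and four such squares cover $\{|t-s|<\beta/4\}$. On this set, $x-\varrho$ would have norm at most $2r_1$. By \eqref{eq:norms}, we would also have $\|x\|\le\|\varrho\|+r_1$. Using $\|\varrho\|\le\beta$, and \eqref{eq:decay} on the complementary set, we would get
\[
\|x-\varrho\|^2=\|x\|^2-\|\varrho\|^2-2(x-\varrho,\varrho)\le7\beta r_1+C\beta^2e^{-\kappa\beta/4}<r_2^2 ,
\]
although $x$ lies beyond the shell.

So all $x^I$ are admissible, and Lemma~\ref{lem:reflect} shows that they belong to $\mathcal M$. By the same lemma, $\mathcal M$ contains a reflection positive kernel. By Lemma~\ref{lem:rigid} this kernel is $\varrho$, which is not admissible. This contradiction completes the proof. \qed

\section{Conditional second moment and cavity analysis}

Throughout this section $\beta_0\le\beta\le(\ln N)^2$, and $N$ is large. We interpolate between independent self-consistent spins and the QSK by means of
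\begin{equation}\label{eq:Zv}
Z_N^v\coloneqq\int\exp\Big(\widehat\cU_v+\frac{Nv}4\|Q_N-\varrho\|^2\Big)d\nu_*^{\otimes N},\qquad0\le v\le\lambda^2 .
\end{equation}
Let $\aav\cdot^v$ be the duplicated Gibbs measure. Then $Z_N^0=1$ and $Z_N^{\lambda^2}=e^{-Np}Z_N(\beta,\lambda)$. Gaussian integration by parts gives
\begin{equation}\label{eq:dv}
\frac d{dv}\E\ln Z_N^v=\frac N4\,\E\aav{\|Q_N-\varrho\|^2-\|R_N\|^2}^v .
\end{equation}

\subsection{Concentration of the overlaps}\label{s:conc}

\begin{prop}\label{prop:conc}
Uniformly in $v$, $\lambda$ and $\beta$,
\[
\E\aav{1[\max\{\|Q_N-\varrho\|,\|R_N\|\}>N^{-1/40}]}^v\le e^{-\sqrt N}.
\]
\end{prop}
\begin{proof}
We write $Z(B)$ for the integral \eqref{eq:Zv} restricted to $B$. Let $\cJ=\cJ_{\beta^3}$ and $\mathcal E=\cJ\cap\{\|Q_N-\varrho\|\le N^{-1/30}\}$. By \eqref{eq:compact},
\[
\E Z(\cJ^c)\le e^{-N\beta^3+CN\beta^2}\le e^{-N}.
\]
We also apply \eqref{eq:compact} with $M=\lceil N^{1/5}\rceil$. It shows that the values of $Q_N$ on $\cJ$, and those of $R_N$ on $\cJ\times\cJ$, are covered by at most $(CN)^{M^2}\le e^{\sqrt N}$ balls of radius $r=N^{-1/11}$.

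\medskip\noindent\emph{Self-overlap.}
If $\|Q_N-x\|\le r$ with $x\in\cS$, then
\[
\frac v4\|Q_N-\varrho\|^2+\frac{\lambda^2}2(\varrho,Q_N)-\cF_0(\lambda^2\varrho)\le\frac12\big((\lambda^2-w)\varrho+wx,Q_N\big)-\frac w4\|x\|^2-p_w+\frac w4r^2 .
\]
Since $\cF_{N,v}\le\cF_{N,u}\le\cF_u$ for every $N$, we get $\E\ln Z(\|Q_N-x\|\le r)\le NA(x)+CN^{9/11}$. We combine Proposition~\ref{prop:cost} with \eqref{eq:Gconc} at $t=N^{4/5}$ and a union bound over the balls. Outside an event of probability $e^{-N^{3/5}/\Lambda}$,
\begin{equation}\label{eq:badQ}
Z(\mathcal E^c)\le\exp(-N^{14/15}/\Lambda).
\end{equation}

\noindent\emph{Replica overlap.}
Under the disorder average, the product of the factors $e^{\widehat\cU_v}$ of two replicas becomes $e^{\frac{Nv}2\|R_N\|^2}$. If $\|R_N-k\|\le r$, then
\[
\frac v2\|R_N\|^2\le\lambda_0^2(k,R_N)-\frac{\lambda_0^2}2\|k\|^2+Cr^2 .
\]
Fix the second replica in $\mathcal E$. Its self-overlap has operator norm at most $|\varrho|_0+N^{-1/30}$. By \eqref{eq:subG},
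\[
\ln\int e^{N\lambda_0^2(k,R_N)}d\nu_*^{\otimes N}\le\frac{\lambda_0^4}2|\varrho|_0\sum_j\|k\xi_j'\|^2\le\frac{N\lambda_0^2}2\big(\theta^2+CN^{-1/30}\big)\|k\|^2 .
\]
Consequently,
\begin{equation}\label{eq:second}
\int_{\mathcal E\times\mathcal E}1[\|R_N-k\|\le r]\,e^{\frac{Nv}2\|R_N\|^2}d\nu_*^{\otimes2N}\le\exp\big(-cN\|k\|^2+CN^{9/11}\big).
\end{equation}
On $\mathcal E$, the remaining factor in \eqref{eq:Zv} is at most $e^{CN^{14/15}}$. Summing over the balls, we see that $(\mathcal E\times\mathcal E)\cap\{\|R_N\|>N^{-1/40}\}$ contributes at most $e^{-cN^{19/20}}$ to $\E(Z_N^v)^2$.

\medskip\noindent\emph{Denominator.}
We have $Z_N^v\ge\widehat Z\coloneqq\int_{\mathcal E}e^{\widehat\cU_v}d\nu_*^{\otimes N}$. Chebyshev's inequality gives $\E\widehat Z=\nu_*^{\otimes N}(\mathcal E)\ge\frac12$, and \eqref{eq:second} gives $\E\widehat Z^2\le e^{CN^{9/11}}$. By the Paley-Zygmund inequality, $\PP(Z_N^v\ge\frac14)\ge e^{-CN^{9/11}}$. Comparison with \eqref{eq:Gconc} yields $\E\ln Z_N^v\ge-\Lambda N^{10/11}$. Hence $\ln Z_N^v\ge-\Lambda N^{10/11}$ outside an event of probability $e^{-N^{3/5}/\Lambda}$. Since $\frac{10}{11}<\frac{14}{15}<\frac{19}{20}$, the proposition follows from \eqref{eq:badQ} and Markov's inequality.
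\end{proof}

\subsection{Proof of Theorem~\ref{thm:exp}}\label{s:cavity}

Consider replicas $\xi^1,\xi^2,\dots$ of the system \eqref{eq:Zv}. For an index $e=(a,a',t,s)$, consisting of two replica labels and two times, set
\begin{align*}
\zeta_e&=\xi^a_N(t)\xi^{a'}_N(s),& Y_e&=\frac1N\sum_{j=1}^N\xi_j^a(t)\xi_j^{a'}(s)-\delta_{aa'}\varrho(t-s),\\
y_e&=\zeta_e-\delta_{aa'}\varrho(t-s),& X_e&=Y_e-\zeta_e/N .
\end{align*}
For fixed labels, these are kernels $\zeta^{aa'}$, $Y^{aa'}$ and so on. The variables $X_e$ do not involve the last spin.

The terms in the exponent of \eqref{eq:Zv} which depend on $\xi_N$ are
\[
\sqrt v\,(\mathsf h,\xi_N)-\frac v2(\xi_N,\varrho\xi_N),\qquad\mathsf h=-\frac1{\sqrt{2N}}\sum_{j<N}(g_{jN}+g_{Nj})\xi_j .
\]
In these two terms we replace $v$ by $\tau v$, with $\tau\in[0,1]$. We denote the resulting disorder-averaged Gibbs expectation by $\sE_\tau$. For a function $f$ of $n$ replicas, Gaussian integration by parts gives
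\begin{equation}\label{eq:cav}
\frac d{d\tau}\sE_\tau f=\frac v2\,\sE_\tau\Big[f\Big(\sum_{a,a'\le n}V^{aa'}-2n\sum_{a\le n}V^{a,n+1}-nV^{n+1,n+1}+n(n+1)V^{n+1,n+2}\Big)\Big],
\end{equation}
where $V^{aa'}=(\zeta^{aa'},X^{aa'})$. Each derivative thus adds one factor $X$, integrated over its times, and $|V^{aa'}|\le\beta\|X^{aa'}\|$. The number of replicas will stay bounded.

Under $\sE_0$, the last spins are independent, have law $\nu_*$, and are independent of the other spins. If $F$ does not involve them, spin-flip symmetry and \eqref{eq:cav} give
\begin{equation}\label{eq:lin}
\sE_0[y_eF]=0,\qquad\frac d{d\tau}\sE_\tau[y_eF]\Big|_{\tau=0}=\sE_0[(\mathcal LX)_eF].
\end{equation}
Here $(\mathcal LX)^{aa}=\frac v2\cC X^{aa}$, and $(\mathcal LX)^{aa'}=vW_0X^{aa'}$ for $a\ne a'$. By \eqref{eq:W}, the operator $\mathcal L$ has norm at most $\theta^2<1$ on bounded functions.

Let $M_k=\sup|\sE_1[Y_{e_1}\cdots Y_{e_k}]|$, where the supremum runs over all indices, and let $M_0=1$.

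\medskip\noindent\emph{Step 1: a priori bounds.}
For $f\ge0$, \eqref{eq:cav} implies $\sE_\tau f\le e^{C\beta^2}\sE_1f$. By Proposition~\ref{prop:conc}, the event $\|X^{aa'}\|>2N^{-1/40}$ has $\sE_\tau$-probability at most $e^{-\sqrt N/2}$. Inserting this back in \eqref{eq:cav} and using Gronwall's lemma, we get $\sE_\tau f\le2\sE_1f+N^{-9}$ for $0\le f\le C$. For $k\in\{2,4\}$, H\"older's inequality then gives
\begin{equation}\label{eq:abs}
\begin{aligned}
\sE_\tau|X_{e_1}\cdots X_{e_k}|&\le C(M_k+N^{-k}),\\
\sE_\tau|X_{e_1}\cdots X_{e_k}V^{aa'}|&\le\Lambda N^{-1/40}(M_k+N^{-k}).
\end{aligned}
\end{equation}

\noindent\emph{Step 2: even moments.}
Let $F$ be a product of $k-1$ factors $Y$, and let $F^-$ be the same product of factors $X$. By symmetry between the sites,
\begin{equation}\label{eq:chain}
\sE_1[Y_eF]=\sE_1[y_eF]\approx\sE_1[y_eF^-]\approx\sE_0[(\mathcal LX)_eF^-]\approx\sE_1[(\mathcal LX)_eF^-]\approx\sE_1[(\mathcal LY)_eF].
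\end{equation}
The errors are of two kinds. In the first and last approximation we exchange $Y$ and $X$. This produces terms with a factor $N^{-1}$ and at least $k-2$ factors $X$, and terms of order $N^{-2}$. The two middle approximations are Taylor expansions in $\tau$, the first of which uses \eqref{eq:lin}. Their remainders contain $k+1$ factors $X$, at least one of them within some $V^{aa'}$.

For $k\in\{2,4\}$ we bound these errors by \eqref{eq:abs} and invert $1-\mathcal L$. This gives
\[
M_k\le\Lambda\big(N^{-1/40}M_k+N^{-1}M_{k-2}+N^{-2}\big).
\]
Hence $M_2\le\Lambda/N$ and $M_4\le\Lambda/N^2$.

\medskip\noindent\emph{Step 3: odd moments.}
For $k=1$, all errors in \eqref{eq:chain} are now $O(\Lambda/N)$. So $M_1\le\Lambda/N$, and then $|\sE_0X_e|\le\Lambda/N$ by \eqref{eq:cav}. Let $g$ be any function of the last spins with $|g|\le C$. Since $\sE_0$ factorizes, another application of \eqref{eq:cav} shows that
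\begin{equation}\label{eq:one}
|\sE_\tau[gX_e]|\le\Lambda/N .
\end{equation}
By \eqref{eq:one} and \eqref{eq:abs}, exchanging $Y$ and $X$ in a product of two or three factors, multiplied by $g$, changes its expectation by $O(\Lambda/N^2)$. For $k=3$, all errors in \eqref{eq:chain} are therefore $O(\Lambda/N^2)$. So $M_3\le\Lambda/N^2$, and the argument which gave \eqref{eq:one} now gives
\begin{equation}\label{eq:three}
|\sE_\tau[gX_{e_1}X_{e_2}X_{e_3}]|\le\Lambda/N^2 .
\end{equation}

\noindent\emph{Step 4: second moments.}
We return to \eqref{eq:chain} with $F=Y_{e'}$. By \eqref{eq:cav} and \eqref{eq:one}, the error of the first approximation is
\[
N^{-1}\sE_1[y_e\zeta_{e'}]=N^{-1}\sE_0[y_ey_{e'}]+O(\Lambda/N^2).
\]
By \eqref{eq:one} and \eqref{eq:three}, the other errors are $O(\Lambda/N^2)$. Inverting $1-\mathcal L$, we obtain, uniformly in the four time variables,
\begin{equation}\label{eq:cov}
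\begin{aligned}
N\,\E\aav{(Q_N-\varrho)\otimes(Q_N-\varrho)}^v&=(1-\tfrac v2\cC)^{-1}\cC+O(\Lambda/N),\\
N\,\E\aav{R_N\otimes R_N}^v&=(1-vW_0)^{-1}W_0+O(\Lambda/N).
\end{aligned}
\end{equation}
We integrate these kernels over the diagonal, insert the result in \eqref{eq:dv}, and integrate over $v\in[0,\lambda^2]$. Since $\Tr W_0^n=(\Tr\varrho^n)^2$, this gives $\E\ln Z_N^{\lambda^2}=\psi(\beta,\lambda)+O(\Lambda/N)$. \qed

\section{From the entropy to the spectral gap}\label{s:main}

In this section $\beta=K\ln N$, as in \eqref{eq:entropy}.

\subsection{Proof of Theorem~\ref{thm:main} -- Part 1}

Choose $\lambda_0\in(\lambda_1,\lambda_c)$. By \eqref{eq:renyi}, \eqref{eq:entropy} and Markov's inequality,
\[
\PP\big(\Delta_N(\lambda)\le\tfrac1{10K}\big)\le\Lambda N^{-9/10}\qquad\text{for each }\lambda\in[0,\lambda_0].
\]
With probability at least $1-\Lambda N^{-1/10}$, the gap therefore exceeds $\frac1{10K}$ at all points of a grid of mesh $N^{-4/5}$ in $[0,\lambda_1]$. It remains to control the gap between grid points.

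As a function of $(g_{jk})$, the energy $E_0(\lambda)$ is Lipschitz with constant $|\lambda|\sqrt{N/2}$. Its law is even in $\lambda$. As a function of $\lambda$, it is $2N$-Lipschitz on the event $\max|U|\le2N$. We combine \eqref{eq:entropy} with Gaussian concentration on a grid of mesh $1/N$. With probability at least $1-1/N$,
\begin{equation}\label{eq:unifE}
\sup_{|\lambda|\le\lambda_0}\big|E_0(\lambda)+Ne_0(|\lambda|)\big|\le\sqrt N\ln N .
\end{equation}

Assume \eqref{eq:unifE}. Let $0\le\lambda\le\lambda_1$, and let $\varphi$ be a normalized eigenvector of $H_N(\lambda)$ with energy at most $E_0(\lambda)+2$. The variational principle gives
\[
E_0(\lambda\pm h)\le E_0(\lambda)+2\pm h\,\langle\varphi,U\varphi\rangle .
\]
Take $h=N^{-1/4}$. Since $e_0'$ is Lipschitz, we obtain
\[
|\langle\varphi,U\varphi\rangle+Ne_0'(\lambda)|\le CN^{3/4}\ln N .
\]
The eigenvalues are continuous and piecewise analytic in $\lambda$, and their slopes are of the form $\langle\varphi,U\varphi\rangle$. Hence $\min\{\Delta_N,1\}$ is Lipschitz on $[0,\lambda_1]$ with constant $CN^{3/4}\ln N$. It varies by $o(1)$ between neighbouring grid points, which proves the claim with $\Delta=\frac1{20K}$. \qed

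\subsection{Proof of Theorem~\ref{thm:main} -- Part 2}

Choose $\lambda_0\in(\lambda,\lambda_c)$. Suppose that $\PP(\Delta_N(\lambda)\ge\Delta)$ stays bounded away from zero along a subsequence, to which we restrict. We show that $\Delta^2\le8b(\lambda_c-\lambda)$.

Let $(\varphi_l)$ be a real orthonormal eigenbasis of $H_N(\lambda)$, with Gibbs weights $\mathsf p_l$. Define a measure on $[0,\infty)$, with values in the positive semidefinite $N\times N$ matrices, by
\[
\mathsf N_{jk}=\sum_{l,m}(\mathsf p_l-\mathsf p_m)(E_m-E_l)\,\langle\varphi_l,S_j^z\varphi_m\rangle\langle\varphi_m,S_k^z\varphi_l\rangle\,\delta_{|E_m-E_l|}.
\]
Its total mass is the Gibbs expectation of $[S_j^z,[H_N,S_k^z]]=4b\,\delta_{jk}S_j^x$. So the mass has operator norm at most $4b$. Let
\[
\mathsf G(z)=\int\frac{\mathsf N(dE)}{E^2+z}.
\]
For $\omega\in\frac{2\pi}\beta\mathbb Z\setminus\{0\}$ and $f(t)=\sqrt{2/\beta}\cos\omega t$, the spectral expansion of the imaginary-time correlations gives $\av{(f,\xi_j)(f,\xi_k)}=\mathsf G_{jk}(\omega^2)$. Hence
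\[
N^{-1}\Tr\mathsf G(\omega^2)=\av{(f,Q_Nf)},\qquad N^{-1}\Tr\mathsf G(\omega^2)^2=N\aav{(f,R_Nf)^2}.
\]
Put $g(\omega^2)=\int_\RR\varrho_{\infty,\lambda}(t)\cos\omega t\,dt$. The allowed frequencies become dense, and the operator norms of $\mathsf G(z)$ and $\mathsf G'(z)$ are at most $4b/z$ and $4b/z^2$. Thus \eqref{eq:cov} at $v=\lambda^2$ shows that for every $z>0$,
\begin{equation}\label{eq:limits}
\frac1N\Tr\mathsf G(z)\to g(z)\ \text{ in probability},\qquad\frac1N\E\Tr\mathsf G(z)^2\to\frac{g(z)^2}{1-\lambda^2g(z)^2}.
\end{equation}

By the first limit, $\mathsf n_N=N^{-1}\Tr\mathsf N$ converges vaguely, in probability, to a non-random measure $\mathsf n$. On the event $\Delta_N\ge\Delta$, transitions of energy below $\Delta$ involve only excited states. There, by \eqref{eq:renyi},
\[
\mathsf n_N([0,\Delta))\le2\Delta(1-\mathsf p_0)\le2\Delta\,\mathfrak s_N .
\]
The right side tends to zero in probability by \eqref{eq:entropy}. Since $\mathsf n$ is non-random, $\mathsf n([0,\Delta))=0$.

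Fix $0<\Delta'<\Delta$. Then $\E\,\mathsf n_N([0,\Delta'])\to0$. So \eqref{eq:limits} remains true for the matrix $\widetilde{\mathsf G}$ obtained by restricting the integral to $E>\Delta'$. The functions $N^{-1}\E\Tr\widetilde{\mathsf G}$ and $N^{-1}\E\Tr\widetilde{\mathsf G}^2$ are analytic and locally uniformly bounded on $\operatorname{Re}z>-\Delta'^2$. By Vitali's theorem, they converge there to analytic functions $g$ and $h$ with
\[
h\,(1-\lambda^2g^2)=g^2 .
\]
On the real interval $(-\Delta'^2,\infty)$ we have $g>0$ and $h\ge0$, and hence $h>0$. The Cauchy-Schwarz inequality for the measure $\mathsf N$ gives $\widetilde{\mathsf G}^2\preceq-4b\,\widetilde{\mathsf G}'$, so $h\le-4b\,g'$. Therefore
\[
\frac d{dz}\big(g^{-1}+\lambda^2g\big)=-\frac{g'}h\ge\frac1{4b}.
\]
We have $g(0)=\chi(\lambda)$. For $-\Delta'^2<z<0$, the last inequality and \eqref{eq:open} give
\[
2\lambda\le g(z)^{-1}+\lambda^2g(z)\le\chi(\lambda)^{-1}+\lambda^2\chi(\lambda)+\frac z{4b}\le2\lambda_c+\frac z{4b}.
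\]
Letting $z\downarrow-\Delta'^2$ and $\Delta'\uparrow\Delta$ proves $\Delta^2\le8b(\lambda_c-\lambda)$. The last assertion of the theorem follows by taking $\lambda$ close to $\lambda_c$. \qed

\appendix
\section{Correlation inequalities via random currents}\label{app}

Consider Ising spins on a finite set with couplings $J\ge0$ or $J+\delta$, where $\delta\ge0$. Fields vanish unless they are indicated, and a semicolon denotes a covariance. The following are variants of Simon's inequality \cite{Sim}.

\begin{lemma}\label{lem:Ising}
For every set $A$ of even cardinality,
\begin{equation}\label{eq:A1}
0\le\av{\sigma_A}_{J+\delta}-\av{\sigma_A}_J\le\sum_{i\in A}\sum_{k,l}\av{\sigma_i\sigma_k}_J\tanh(\delta_{kl})\,\av{\sigma_l\sigma_{A\setminus\{i\}}}_{J+\delta}.
\end{equation}
If $|A|=2$, either term of the sum over $i$ suffices. Moreover, for every field $h\ge0$,
\begin{equation}\label{eq:A2}
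0\le\av{\sigma_i;\sigma_j}_{J+\delta,h}\le\av{\sigma_i\sigma_j}_J+\sum_{k,l}\av{\sigma_i\sigma_k}_J\,\delta_{kl}\,\av{\sigma_l;\sigma_j}_{J+\delta,h}.
\end{equation}
\end{lemma}
\begin{proof}
Regard $J$ and $\delta$ as the weights of parallel edges. Let $n_1$ be a current on all edges, and $n_2$ a current on the $J$-edges. A $J$-cluster is a connected component of the $J$-edges on which $n_1+n_2>0$. We use the switching lemma for nested graphs; see \cite{Aiz} and \cite[Lemma~2.2]{ADS}. It states that the total weight of the pairs with sources $(A',B)$ equals the total weight of those pairs with sources $(A'\triangle B,\emptyset)$ in which every $J$-cluster contains an even number of points of $B$.

Take $A'=\emptyset$ and $B=A$. The difference in \eqref{eq:A1} is then the normalized weight of the pairs with sources $(A,\emptyset)$ in which some $J$-cluster contains an odd number of points of $A$. Such a cluster contains some $i\in A$, and if $|A|=2$ we may prescribe $i$. By parity, a $\delta$-edge $kl$ with odd current leaves the cluster at a vertex $k$. For given $i,k,l$, we retain only the conditions that this current is odd and that $i$ and $k$ lie in the same $J$-cluster. Summing over even instead of odd values of the current extracts the factor $\tanh\delta_{kl}$. It changes the sources of $n_1$ to $A\triangle\{k,l\}$ and leaves the $J$-clusters unchanged. We drop the parity condition and switch with $B=\{i\}\triangle\{k\}$. This gives \eqref{eq:A1}.

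For \eqref{eq:A2}, represent the field by a ghost spin. In the sum of two independent sourceless currents for $(J+\delta,h)$, let $\Omega$ be the set of sites which are not connected to the ghost. Switching, and conditioning on the cluster of the ghost, gives the identity \cite{ABF}
\[
\av{\sigma_i;\sigma_j}_{J+\delta,h}=\E\big[\av{\sigma_i\sigma_j}^\Omega_{J+\delta}\big].
\]
On the right is the zero-field model on $\Omega$, and the correlation is read as zero unless $i,j\in\Omega$. We apply \eqref{eq:A1} in $\Omega$, bound the $J$-correlations in $\Omega$ by those in the full system using Griffiths' inequality, and take the expectation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
Divide $\TT$ into cells of length $\eta$, and place one spin in each. The normalized measure $\nu$ is the weak limit, as $\eta\downarrow0$, of the periodic Ising chain whose nearest-neighbour coupling $J_\eta$ is given by $e^{-2J_\eta}=b\eta$. A kernel $x\ge0$ adds the ferromagnetic couplings obtained by integrating $x$ over pairs of cells, and a field is treated in the same way. All correlation functions converge.

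Griffiths' inequality and \eqref{eq:A2} give the first assertion. The second follows from Aizenman's identity \cite{Aiz}, which expresses the fourth cumulant of a zero-field ferromagnet as $-2\av{\sigma_1\sigma_2}\av{\sigma_3\sigma_4}$ times a probability. For the third, let $J$ consist of the couplings of the free model on $I$, and let $\delta$ consist of all remaining ones. In \eqref{eq:A1}, only sites $k\in I$ contribute, and $\av{\sigma_i\sigma_k}_J\le\av{\sigma_i\sigma_k}_{J+\delta}$. We use $\tanh\delta_{kl}\le1$ for the two nearest-neighbour bonds across $\partial I$, and $\tanh\delta_{kl}\le\delta_{kl}$ for all others.
\end{proof}

\end{document}
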